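\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\IR{\mathbb{R}}
\def\cG{\mathcal{G}}
\def\tG{\widetilde{\mathcal{G}}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{Exponential equidistribution for standard pairs\\ in dispersing billiard flows with corners and cusps}
\author{Claude}
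\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that standard pairs equidistribute exponentially fast under the flow of every planar dispersing billiard with finite horizon. Corner points and cusps are allowed, and the standard pair may touch the scatterers. In particular all these flows mix exponentially; with corners or cusps only superpolynomial bounds seem to have been known. For tables without corner points, the constants depend on the table only through bounds on the free flight, the curvature and its derivative. The exponential mixing theorem of Baladi, Demers and Liverani is not used, and is obtained as a special case.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General introduction}

A standard pair is a probability measure carried by a single unstable curve. Averaging arguments for mechanical models, such as those of \cite{ChD}, produce measures of this kind, and one has to know how fast they relax to equilibrium. B\'alint, N\'andori, Sz\'asz and T\'oth \cite{BNST} proved that the relaxation is exponential under the flow of a finite horizon Sinai billiard. In Section 4 of their paper they leave three questions open.
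\begin{enumerate}
\item Are the constants uniform over tables with common geometric bounds?
\item Does the theorem hold for tables with corner points?
\item Can the curve be allowed to approach the scatterers?
\end{enumerate}
The first two restrictions are inherited from the theorem of Baladi, Demers and Liverani \cite{BDL}, on which their proof rests. We answer all three questions affirmatively, the first for the smooth tables for which it was asked. We also allow cusps.

For the collision map, exponential mixing is due to Young \cite{Y} for smooth scatterers. Chernov \cite{Ch99} treated corner points under a complexity assumption, which De Simoi and T\'oth \cite{DT} removed. Stenlund, Young and Zhang \cite{SYZ} obtained uniform bounds over families of smooth tables. With cusps the map mixes only slowly \cite{ChM07}. For the flow with smooth scatterers, Chernov's stretched exponential bound \cite{Ch07} preceded \cite{BDL}; see \cite{DL} for a recent survey. For flows with corners or cusps, the best results we know of give superpolynomial decay for observables that are smooth along the flow, and are due to Melbourne and to B\'alint and Melbourne \cite{BM,M}. We know of no earlier exponential bound for the flow that is uniform in the table.

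Section \ref{sec:prelim} introduces a convenient cross-section and states the geometric facts we need. Section \ref{sec:proof} proves the main theorem, and Section \ref{sec:open} says what remains open. The geometric facts are proved in the Appendix.

\subsection{Setup and Main Theorem}

\subsubsection{Billiard table}

The table $Q\subset\mathbb T^2$ is the closure of a connected open set. Its boundary consists of finitely many compact $C^2$ curves with Lipschitz curvature, the \emph{walls}, which meet only at their endpoints. Each endpoint is shared by exactly two wall ends and is called a \emph{corner point}. It is a \emph{cusp} if the interior angle there is zero.

The billiard flow $\Phi^t$ acts on $M=Q\times S^1$ and preserves the normalized volume $\mu$. We write phase points as $(q,v)$ with $v=(\cos\omega,\sin\omega)$, and put $v^\perp=(-\sin\omega,\cos\omega)$. A collision is described by the arc length $r$ on the wall and the angle $\varphi$ from the inner normal to the outgoing velocity. The orientation is such that $d\omega=\cK\,dr+d\varphi$, where $\cK$ is the curvature. The free flight after a collision $x$ is $\tau(x)$. Our reference for elementary facts is \cite{ChM06}.

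\subsubsection{Assumptions and statement of the theorem}

\begin{assumption}[Dispersing walls]\label{a1}
The walls bulge into $Q$, and $0<\kappa_{\min}\le\cK\le\kappa_{\max}$ and $\Lip(\cK)\le\kappa'_{\max}$ on each of them.
\end{assumption}

\begin{assumption}[Finite horizon]\label{a2}
Every segment in the interior of $Q$ has length at most $\tau_{\max}$.
\end{assumption}

If there are no corner points, then $\tau\ge\tau_{\min}>0$, and we put
\[\cR_Q=(\tau_{\min},\tau_{\max},\kappa_{\min},\kappa_{\max},\kappa'_{\max}).\]
These bounds need not be sharp.

\begin{definition}\label{def:sp}
A \emph{$u$-curve} is a curve $W=\{\Phi^{t(x)}x: x\in W_0\}$, where $W_0$ is a curve of collisions with $dr\,d\varphi>0$ and $0\le t(x)<\tau(x)$. It is \emph{$\Gamma$-regular} if
\begin{itemize}
\item $W$ is twice differentiable, with length and curvature at most $\Gamma$;
\item its angle with the flow direction is at least $1/\Gamma$;
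\item the collision points of $W_0$ are at distance at least $1/\Gamma$ from the cusps, if there are any.
\end{itemize}
For $X,Y\in W$, let $s^+(X,Y)$ be the least $n\ge1$ such that the $n$-th collision is not continuous on the arc from $X$ to $Y$. A \emph{standard pair} is a $u$-curve with a probability density $\phi$, with respect to arc length $m_W$, such that for some $\Theta\in(0,1)$
\[\|\phi\|_\Theta:=\sup\phi+\sup_{X\ne Y}\Theta^{-s^+(X,Y)}|\phi(X)-\phi(Y)|<\infty .\]
\end{definition}

For a Borel function $F:M\to\IR$, let $\osc_\eps F(X)$ be its oscillation on the $\eps$-ball about $X$. As in \cite{Ch07,BNST}, $F$ is \emph{generalized $\alpha$-H\"older} if
\[\var_\alpha F:=\sup_{\eps>0}\eps^{-\alpha}\int_M\osc_\eps F\,d\mu+\sup F-\inf F<\infty .\]

\begin{theorem}\label{thm:main}
Let $Q$ satisfy Assumptions \ref{a1} and \ref{a2}, and let $0<\Theta<1$, $0<\alpha\le1$ and $\Gamma\ge1$. There are $a=a(Q,\Theta,\alpha)>0$ and $\cC=\cC(Q,\Theta,\alpha,\Gamma)$ such that
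\[\left|\int_W(F\circ\Phi^t)\,\phi\,dm_W-\int_MF\,d\mu\right|\le\cC\,\|\phi\|_\Theta\,\var_\alpha F\;e^{-at}\]
for every standard pair $(W,\phi)$ with $W$ $\Gamma$-regular, every generalized $\alpha$-H\"older $F$, and every $t\ge0$.

Moreover, if $Q$ has no corner points, then $a$ and $\cC$ depend on $Q$ only through $\cR_Q$.
\end{theorem}

The curves of \cite{BNST} are $\Gamma$-regular with $\Gamma$ independent of their distance $\eps_0$ from the scatterers. The condition at the cusps reflects the fact that all rays issuing from a point deep in a cusp leave it close to its axis. The same proof gives exponential mixing.

\begin{theorem}\label{thm:mix}
Under Assumptions \ref{a1} and \ref{a2}, for $0<\alpha\le 1$ there are $a>0$ and $\cC$, depending on $Q$ and $\alpha$, such that for all $t\ge0$
\[\left|\int_M(F\circ\Phi^t)\,G\,d\mu-\int_MF\,d\mu\int_MG\,d\mu\right|\le\cC\,\var_\alpha F\,\var_\alpha G\;e^{-at}.\]
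Without corner points, they depend on $Q$ only through $\cR_Q$.
\end{theorem}

\subsection{Some words about the proof}

Following Dolgopyat \cite{D} and Liverani \cite{L}, we bound the resolvent of the flow at a frequency $b$, and we get cancellation from the contact form. The resolvent is measured by its integrals over unstable curves. Nearby curves are compared by matching their images piece by piece, as in Demers and Zhang \cite{DZ}.

The main point is that, with the right phase, two curves can be compared at any distance well below $|b|^{-1/2}$. This scale is familiar from Tsujii's work on smooth contact flows \cite{T}. The integrals over all curves in a small box then become values of the Fourier transform of one function on one curve. By Plancherel's theorem most of these values are small. No stable or unstable foliation, exact or approximate, has to be constructed.

The argument tolerates polynomial losses near the singularities, and this is why corners and cusps do no harm. It needs only two dynamical inputs, a growth lemma and ergodicity. We prove both in the generality required.

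\section{Preliminaries}\label{sec:prelim}

\subsection{Convention on constants}

The letters $C$ and $c$ denote positive constants that depend only on $Q$, unless other dependence is indicated. They may change from line to line. If $Q$ has no corner points, all constants and exponents depend on $Q$ only through $\cR_Q$. The tables with a given $\cR_Q$ form a compact set in the $C^2$ topology; this is the reason for admitting Lipschitz curvature.

The variation $\Var g$ of a function on an interval is always computed after extending $g$ by zero. For a function on a collection of intervals it is the sum of these variations.

\subsection{Dispersing beams}

A \emph{beam} is a $C^{1,1}$ family of rays $(q(\omega),v(\omega))$, parametrized by direction, whose radius of curvature $\varrho=\langle q',v^\perp\rangle$ is nonnegative. Put
\[\chi=\varrho'-\langle q',v\rangle .\]
Moving the base points by $t(\omega)$ along the rays adds $t$ to $\varrho$ and leaves $\chi$ unchanged. At a collision the mirror equation \cite[Chapter 3]{ChM06} reads
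\begin{equation}\label{mirror}
\Lambda:=\left|\frac{d\omega^+}{d\omega^-}\right|=1+\frac{2\cK\varrho^-}{\cos\varphi},\qquad \varrho^+=\frac{\varrho^-}{\Lambda},\qquad \cos\varphi\,dr=\varrho^+d\omega^+ .
\end{equation}
Thus $\varrho^+\le\cos\varphi/(2\cK)$ and $\frac12\le d\varphi/d\omega^+\le1$. The \emph{width} $\varrho\,|d\omega|$ never decreases. We write $J$ for the product of the factors $\Lambda$ along a piece of orbit.

\begin{lemma}\label{lem:chi}
There is $C_0$ such that, almost everywhere,
\[|\chi^+|-C_0\le\Lambda^{-3}(|\chi^-|-C_0),\qquad |d\log\Lambda|\le C(1+|\chi^-|)\frac{|d\varphi|}{\cos\varphi}.\]
\end{lemma}

\begin{proof}
Let $k=\cos\varphi/(2\cK)$, so that $|dk|+|dr|\le C|d\omega^+|$. Differentiating $1/\varrho^+=1/\varrho^-+1/k$ gives
\[d\varrho^+=\Lambda^{-2}d\varrho^-+(1-\Lambda^{-1})^2dk.\]
Also $d\varrho^\pm=\chi^\pm d\omega^\pm+\sin\varphi\,dr$. Hence $|\chi^+|\le\Lambda^{-3}|\chi^-|+C_0(1-\Lambda^{-3})$. The second bound follows from $\Lambda=(k+\varrho^-)/k$.
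\end{proof}

\subsection{Corner series and a transparent section}

A \emph{link} is a segment between consecutive collisions. Fix a small $r_0$. A link is \emph{short} if it joins the two walls at a corner point of angle less than $\pi$, and both its ends are within $r_0$ of that point, measured along the bisector. All other links are \emph{long}; their lengths are at least $c$. A \emph{series} is a string of collisions joined by short links.

\begin{lemma}\label{lem:series}
\begin{enumerate}
\item[(a)] A series is finite and lasts a time at most $C$. Unless it takes place at a cusp, it has at most $C$ collisions.
\item[(b)] There is $\gamma\in(0,1]$ with the following property. Suppose a ray of a beam starts and ends at distance at least $d_0$ from the cusps, and its $n$ collisions in between form a series. Then $J\ge c(d_0)\,n^{1+\gamma}$.
\end{enumerate}
\end{lemma}

This is proved in Section \ref{app:cusp}. By (a), every orbit segment of length $C$ contains a long link. By \eqref{mirror}, $J$ therefore grows exponentially in time.

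Since $\partial Q$ contains no segment, compactness shows that every long link has a subsegment of length $c$ at distance at least $c$ from $\partial Q$. Take a $\mathbb Z^2$-periodic array of discs with disjoint closures and finite horizon, and shrink it by a large integer factor. Keep the discs that lie in $Q$ at distance at least $c_0$ from $\partial Q$. If $c_0$ is small and the array is fine, every long link passes through one of them. These discs are transparent: they do not affect the motion. (Transparent walls are also used in \cite[Appendix]{BNST}.)

To a disc with centre $q_i$ and radius $r_i$ we attach the cylinder
\[\Sigma_i=\{(q_i+\xi v^\perp,v):\ |\xi|<r_i,\ v\in S^1\},\]
with coordinates $(\omega,\xi)$. Let $\Sigma=\bigcup\Sigma_i$ and let $T_0$ be the first return map to $\Sigma$. It preserves $d\nu=d\omega\,d\xi$. Its return time $\sigma_0$ lies between $c$ and $C$, and the collisions between two returns form at most one series.

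We work with a power $T=T_0^{n_0}$ and its return time $\sigma$. The integer $n_0$ is fixed in Section \ref{app:growth}. It is so large that $J\ge3$ over one step of $T$, for every beam. The flow preserves the form $\langle dq,v\rangle$, which equals $-\xi\,d\omega$ on $\Sigma$. Hence
\begin{equation}\label{contact}
d\sigma=\xi\,d\omega-T^*(\xi\,d\omega).
\end{equation}

A ray becomes \emph{singular} when it meets a corner point or is tangent to a wall or a disc. For one flight from a wall or from $\Sigma$, the singular rays lie on at most $C$ decreasing curves, while beams are increasing curves. So in one flight a beam of bounded length is cut at most $C$ times. In particular only countably many of its rays are ever singular, and we ignore them in integrals.

\subsection{Fronts, growth and ergodicity}

Put $C_1=\tau_{\max}+1/(2\kappa_{\min})$ and $D=C_0+2$.

\begin{definition}
A \emph{front} over an interval $I$ is a function $h\in C^{2,1}(I)$ such that the curve $X_h(\omega)=(\omega,h'(\omega))$ lies in a given cylinder of $\Sigma$ and
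\[c_0\le h''\le C_1,\qquad|h'+h'''|\le D.\]
For a front $V=(h,I)$ we denote by $m_V$ the measure $d\omega$ on this curve.
\end{definition}

A front is a beam with $\varrho=h''$ and $\chi=h'+h'''$. The lines of slope $c_0$ foliate $\Sigma$ by fronts. On an interval free of singular rays, \eqref{contact} shows that
\begin{equation}\label{image}
T\circ X_h=X_{h_1}\circ\Omega,\qquad h_1\circ\Omega=h-\sigma\circ X_h,\qquad|\Omega'|=J\ge3 .
\end{equation}
Here $\Omega$ is the new direction, and the middle equation defines $h_1$. By Lemma \ref{lem:chi}, $h_1$ is again a front, and even $|h_1'+h_1'''|\le D-1$.

For small $\eta>0$ define the \emph{bad set} $B_\eta\subset\Sigma$ by declaring $x\notin B_\eta$ when the following hold.
\begin{itemize}
\item The $\eta$-ball about $x$ lies in $\Sigma$.
\item Its orbits are nonsingular up to time $\sigma$ and have at most $1/\eta$ collisions.
\item On this ball $T$, $\sigma$, and the times and coordinates of the collisions have $C^{1,1}$ norms at most $1/\eta$.
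\end{itemize}

\begin{theorem}[Growth]\label{thm:growth}
For a suitable $n_0$ and some $\beta\in(0,1]$ the following hold for every front $V=(h,I)$.
\begin{enumerate}
\item[(a)] $T$ carries a density $g\ge0$ on $V$ to a density on countably many fronts, whose variation is at most $\frac12\Var g+C\|g\|_1$.
\item[(b)] $m_V(T^{-k}B_\eta)\le C\eta^\beta(|I|+2^{-k})$ for all $k\ge0$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Entrance]\label{lem:entrance}
Let $W$ be a $\Gamma$-regular $u$-curve and $N\ge1$. After removal of a subset of length at most $C(\Gamma)N^{-\gamma}$, the flow carries $W$ onto countably many fronts in a point-dependent time at most $C(\Gamma)$. Arc length is carried to a density of variation at most $C(\Gamma)N^3$.
\end{lemma}

\begin{theorem}[Ergodicity]\label{thm:erg}
The flow is ergodic.
\end{theorem}

The proofs are in Sections \ref{app:growth} and \ref{app:erg}. Ergodicity is of course classical for smoother walls \cite{S,ChM06,Re}. We include a proof because we need it for the limits of tables with a common $\cR_Q$.

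\section{Proof of the main theorem}\label{sec:proof}

Throughout this section
\[\delta=\beta/200,\qquad p=\delta/200 .\]

\subsection{The resolvent and its norm}

Let $\cH$ be a finite-dimensional complex Hilbert space. Let $Z$ be an operator on $\cH$ with spectrum in the open right half-plane and norm $\zeta\le\zeta_0$, where $\zeta_0$ is a small constant. For $b\in\IR$ and a Lipschitz function $F:M\to\cH$ put
\[U(t)=e^{-t(ib+Z)},\qquad R=\int_0^\infty U(t)\,F\circ\Phi^t\,dt .\]
Then $R$ is bounded, $U(t)\to0$ as $t\to+\infty$, and $\|U(t)\|\le e^{\zeta|t|}$ for all real $t$. No constant below depends on $\cH$, $Z$, $b$ or $F$. In the end $Z$ will be a Jordan block, so that the coordinates of $R$ are the Taylor coefficients of the usual resolvent.

On $\Sigma$ we have
\begin{equation}\label{renewal}
R=f+U(\sigma)\,R\circ T,\qquad f=\int_0^\sigma U(t)\,F\circ\Phi^t\,dt .
\end{equation}
Put $\sB=(1+|b|)\|F\|_{\Lip}$, where the Lipschitz norm includes the supremum. Then $\|f\|\le C\sB$. On the $\eta$-ball about a point outside $B_\eta$, $f$ has Lipschitz constant at most $C\eta^{-2}\sB$.

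For a front $V=(h,I)$ write $\langle V,R\rangle=\int_IU(-h)R(X_h)\,d\omega$, and let
\[\sA=\sup|I|^{p-1}\|\langle V,R\rangle\|<\infty .\]
The supremum is over \emph{normalized} fronts: those for which $|I|\le1$ and $h$ vanishes somewhere. Our goal is the following estimate.

\begin{theorem}\label{thm:apriori}
If $\zeta_0$ is small enough and $\int F\,d\mu=0$, then $\sA\le C(1+|b|)^2\|F\|_{\Lip}$.
\end{theorem}

\begin{lemma}\label{lem:bv}
For a front $(h,I)$, an operator-valued function $g$ on $I$, and $0<s\le1$,
\[\left\|\int_Ig\,U(-h)R(X_h)\,d\omega\right\|\le Ce^{\zeta\sup|h|}\,s^{-p}\,(\|g\|_1+s\Var g)\,\sA .\]
\end{lemma}

\begin{proof}
Let $g_k$ be the step function obtained by averaging $g$ on a grid of mesh $2^{-k}s$. By the definition of $\sA$, a step function on this grid contributes at most $e^{\zeta\sup|h|}(2^{-k}s)^{-p}\sA$ times its $L^1$ norm. Now write $g=g_0+\sum(g_{k+1}-g_k)$, and use $\|g_0\|_1\le\|g\|_1$ and $\|g_{k+1}-g_k\|_1\le2^{-k}s\Var g$.
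\end{proof}

\subsection{Families and their shadows}

A \emph{scale} is a number $\ell>0$ below a sufficiently small constant. We always associate with it
\[\eps=\ell^{3/2},\qquad\eta=\ell^{1/100}.\]
A \emph{family} $\cG$ of scale $\ell$ is a finite collection of \emph{arcs} $(h,I,w)$, where $h$ is a front over $I$, $\ell\le|I|\le2\ell$, and $w>0$ is a weight. It defines the measure $m_\cG=\sum w\,m_{(h,I)}$, of total mass $|\cG|$.

A \emph{shadow} $\tG$ assigns to each arc a front $\tilde h$ over $I$, in the same cylinder, with $|\tilde h'-h'|\le\eps$. We put
\[m_{\tG}=\sum w\,m_{(\tilde h,I)},\qquad\tG(R)=\sum w\int_IU(-h)\,R(X_{\tilde h})\,d\omega .\]
Note that the phase is that of the original arc. The \emph{trivial} shadow $\tilde h=h$ defines $\cG(R)$.

The \emph{successor} $\cG'$ of $\cG$ at a scale $\ell'\le2\ell$ is built as follows.
\begin{enumerate}
\item Discard the arcs contained in $B_\eta$, and call the remaining family $\cG^\circ$.
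\item Map each remaining arc by \eqref{image}, and shorten $\Omega(I)$ by $\eps/\eta$ at both ends. The resulting interval $I'$ has length at least $2\ell$.
\item Cut $I'$ into equal pieces of length in $[\ell',2\ell']$, each with weight $w'=w\min_I(1/J)$.
\end{enumerate}
Clearly $m_{\cG'}\le T_*m_\cG$.

\begin{lemma}\label{lem:step}
Let $\tG$ be a shadow of $\cG$. For each arc of $\cG^\circ$, the image $\tilde h_1$ of $\tilde h$ is defined over $I'$ and satisfies $|\tilde h_1'-h_1'|\le\eps/2$. Let $\tG'$ be formed by these images, and put $e(\cG)=m_\cG(B_\eta)+\ell^{1/4}|\cG|$.
\begin{enumerate}
\item[(a)] The measures $T_*m_{\tG}$ and $m_{\tG'}$ differ by at most $Ce(\cG)$ in total variation.
\item[(b)] If the shadow is trivial, or if $1+|b|\le\ell^{-8/3}$, then
\[\|\tG(R)-\tG^\circ(f)-\tG'(R)\|\le Ce^{\zeta\sup|h|}\,\eps^{-p}\,e(\cG)\,\sA .\]
\end{enumerate}
\end{lemma}

\begin{proof}
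Add a constant to $\tilde h$ so that it agrees with $h$ somewhere. For a discarded arc, apply Lemma \ref{lem:bv} on $\tilde h$ with $g=wU(\tilde h-h)$ and $s=\eps$. Here $\|g\|_1+\eps\Var g\le Cw\ell$. So the discarded arcs are accounted for by the term $m_\cG(B_\eta)$.

An arc of $\cG^\circ$ and its shadow lie in a ball on which $T$ has $C^{1,1}$ norm at most $1/\eta$. Mark the quantities \eqref{image} of the shadow with a tilde, and let $x=X_h(\omega)$ and $\tilde x=X_{\tilde h}(\omega)$. We have $|\Omega-\tilde\Omega|\le\eps/\eta$, so $I'\subset\tilde\Omega(I)$. We compare distances, Jacobians and phases in turn.

\emph{Distances.} The matrix $DT(\tilde x)$ has determinant one and sends $(1,\tilde h'')$ to $\pm\tilde J\,(1,\tilde h_1'')$. It therefore divides vertical distances from the tangent line of the shadow by $\tilde J$. By Taylor's formula, on $I'$,
\[|h_1'-\tilde h_1'|\le\eps/3+C\eps^2\eta^{-2}\le\eps/2 .\]

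\emph{Jacobians.} Third derivatives of fronts are bounded, so interpolation gives $|h''-\tilde h''|\le C(\eps/\ell+\ell)\le C\ell^{1/2}$. Hence $|J-\tilde J|\le C\ell^{1/2}/\eta$. Both $J$ and $\tilde J$ have Lipschitz constant at most $C/\eta$.

\emph{Phases.} When $\tilde\Omega(\omega)\in I'$, \eqref{image} gives
\begin{equation}\label{phase}
(\tilde h_1-h_1)(\tilde\Omega)-(\tilde h-h)=[\sigma(x)-\sigma(\tilde x)]+[h_1(\Omega)-h_1(\tilde\Omega)].
\end{equation}
By \eqref{contact}, the first bracket is $-\int\xi\,d\omega$ along the image of the vertical segment from $\tilde x$ to $x$. The second is $\int\xi\,d\omega$ along $X_{h_1}$. Both paths end at $Tx$, have the same increment of $\omega$, and have length at most $C\eps/\eta$. So \eqref{phase} is $O(\eps^2\eta^{-2})$.

Now insert \eqref{renewal} and change variables. The contribution of the arc to the left side of (b) is $\int g\,U(-\tilde h_1)R(X_{\tilde h_1})\,d\omega$, where
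\[g=\big[w\tilde J^{-1}U(\tilde h-h)\big]\circ\tilde\Omega^{-1}-w'\mathbf 1_{I'}\,U(\tilde h_1-h_1).\]
The three comparisons yield
\begin{align*}
\|g\|_1&\le Cw\ell\,\big(\ell^{1/2}\eta^{-1}+(1+|b|)\eps^2\eta^{-2}\big),\\
\Var g&\le Cw\,\big(1+(1+|b|)\eps\ell\eta^{-1}\big).
\end{align*}
For the trivial shadow the terms containing $b$ are absent. Otherwise $(1+|b|)\eps^2\le\ell^{1/3}$. In both cases $\|g\|_1+\eps\Var g\le Cw\ell^{5/4}$, and Lemma \ref{lem:bv} with $s=\eps$ proves (b). The $L^1$ bound with $U\equiv1$ proves (a).
\end{proof}

\subsection{Growing and comparing families}

Fix a normalized front $V=(h,I)$ and put $\lambda=|I|$. Let $N\ge1$ satisfy $2^{-\delta N}\le\lambda$. A family is \emph{subordinate at time $N$} if its arcs are disjoint pieces of the $N$-th image of $V$ under \eqref{image}, and $m_\cG\le T^N_*m_V$. Its functions $h$ are then bounded by $CN$.

\begin{proposition}\label{prop:grow}
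For every scale $\ell$ there is a family $\cG$ of that scale, subordinate at time $N$, such that $|\cG|\ge\lambda(1-C\ell^\delta)$ and
\[\|\langle V,R\rangle-\cG(R)\|\le Ce^{C\zeta N}\lambda\,(\ell^{\delta/2}\sA+N\sB).\]
For each $|z|\le\eps$, the translates $\tilde h=h+z\omega$ of its arcs form a shadow.
\end{proposition}

\begin{proof}
Let $\ell_k=2^{k-N}\ell$. Cut $V$ into a family $\cG_0$ of scale $\ell_0$ with unit weights, and take successors $\cG_k$ at the scales $\ell_k$. We have $\eta_k^\beta=\ell_k^{2\delta}$ and $\ell_k^\delta2^{-k}\le\ell_0^\delta\le\lambda$. So Theorem \ref{thm:growth}(b) gives $e(\cG_k)\le C\lambda\ell_k^\delta$. Put $\cG=\cG_N$, and sum Lemma \ref{lem:step} for trivial shadows over $k<N$.

The last images satisfy $|h'+h'''|\le D-1$. They are at distance at least $c\eta^2$ from $\partial\Sigma$, because $\|DT^{-1}\|=\|DT\|$ for an area preserving map. So their translates are fronts.
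\end{proof}

\begin{proposition}\label{prop:compare}
Let $\cG$ be a family of scale $\ell$, subordinate at time $N$, and let $\tG$ be a shadow.
\begin{enumerate}
\item[(a)] If $H:\Sigma\to[0,1]$ is Borel and $L$-Lipschitz in $\xi$, then for all $n\ge0$
\[\left|\int H\circ T^n\,d(m_\cG-m_{\tG})\right|\le C\lambda\,(\ell^\delta+2^{-n}L).\]
\item[(b)] If $1+|b|\le\ell^{-8/3}$, then $\|\cG(R)-\tG(R)\|\le Ce^{C\zeta N}\lambda\,\ell^{\delta/2}(\sA+\sB)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take successors $\cG_k$ at the scales $\ell_k=2^{-2k/3}\ell$. Then $\eps_k=2^{-k}\eps$, so by Lemma \ref{lem:step} the images $\tG_k$ remain shadows. Since $2^{-N}\le\lambda$, Theorem \ref{thm:growth}(b) again gives $e(\cG_k)\le C\lambda\ell_k^\delta$.

For (a), apply Lemma \ref{lem:step}(a) $n$ times, to the given shadow and to the trivial one. The integrals of $H$ over $\cG_n$ and $\tG_n$ differ by at most $\lambda L\eps_n$.

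For (b), use Lemma \ref{lem:step}(b) in the same way. Together with the Lipschitz bound on $f$, it shows that $\cG_k(R)-\tG_k(R)$ changes in the $k$-th step by at most
\[Ce^{C\zeta(N+k)}\lambda\,\big(\ell_k^{\delta/2}\sA+\eps_k\eta_k^{-2}\sB\big).\]
For small $\zeta_0$ these bounds decay geometrically. Finally, $\cG_k(R)$ and $\tG_k(R)$ tend to zero, because $R$ is bounded and $-h\to+\infty$ uniformly on the arcs.
\end{proof}

\begin{corollary}\label{cor:nc}
Let $N$ be even with $2^{-\delta N/2}\le\lambda$, and let $H$ be as above. For every scale $\ell$,
\[\int H\circ T^N\,dm_V\le C\lambda\left(\ell^{-5/2}\int H\,d\nu+\ell^\delta+2^{-N/2}L\right).\]
\end{corollary}

\begin{proof}
Take the family of Proposition \ref{prop:grow} at time $N/2$. Compare it with its translates by Proposition \ref{prop:compare}(a), with $n=N/2$, and average over $|z|\le\eps$. The averaged measure has density at most $\sum w/(2\eps)\le\lambda\ell^{-5/2}$ with respect to the invariant measure $\nu$.
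\end{proof}

From now on we use
\begin{equation}\label{N}
N=2\left\lceil\delta^{-1}\log_2\frac1{\lambda\ell}\right\rceil,\qquad\text{so that}\qquad Ne^{C\zeta N}\le C(\lambda\ell)^{-p}
\end{equation}
once $\zeta_0$ is small enough.

\subsection{Cancellation at high frequencies}

\begin{proposition}\label{prop:high}
There is $b_0$ such that $\sA\le C(1+|b|)\,\sB$ whenever $|b|\ge b_0$. Here $F$ need not have mean zero.
\end{proposition}

\begin{proof}
Let $\ell=(1+|b|)^{-3/8}$ and $A_1=\eps^{-p}\sA$; we may assume $\sA>0$. Take a normalized front $V$, and $N$ as in \eqref{N}.

\emph{Step 1: arcs over a common grid.} Apply Proposition \ref{prop:grow} at the scale $\ell^{1/2}$. Divide the circle of directions into equal intervals of length in $[\ell,2\ell]$. From each arc keep the parts over those grid intervals that are at distance at least $\ell^{3/4}$ from its ends. This removes a fraction $O(\ell^{1/4})$ of the mass, in pieces longer than $\ell$. We get a subordinate family $\cG$ of scale $\ell$ with
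\begin{equation}\label{step1}
\|\langle V,R\rangle-\cG(R)\|\le Ce^{C\zeta N}\lambda\,(\ell^{\delta/4}\sA+N\sB).
\end{equation}

\emph{Step 2: one shadow for each box.} Sort the arcs into groups according to their cylinder, their grid interval $I$, and the integer part of $2h'(\omega_I)/\eps$, where $\omega_I$ is the centre of $I$. There are at most $C/(\ell\eps)$ groups. In each group select one front $\tilde h$, and subtract a constant so that $\tilde h(\omega_I)=0$. For an arc $h_i$ of the group put
\[d_i=h_i-h_i(\omega_I)-\tilde h,\qquad y_i=d_i'(\omega_I),\qquad\text{so that }|y_i|\le\eps/2 .\]
The longer arcs of Step 1 are disjoint. Hence $d_i'$ does not change sign within distance $\ell^{3/4}=\eps^{1/2}$ of $\omega_I$. Since $d_i'''$ is bounded, Taylor's formula at $\omega_I\pm\ell^{3/4}$ forces $|d_i''(\omega_I)|\le C\ell^{3/4}$. Thus, on $I$,
\begin{equation}\label{parallel}
d_i'=y_i+O(\ell^{7/4}),\qquad U(-d_i)=e^{iby_i(\omega-\omega_I)}+O(\ell^{1/12}).
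\end{equation}
In particular $|d_i'|\le\eps$. So assigning $\tilde h$ to all arcs of its group defines a shadow $\tG$, to which Proposition \ref{prop:compare}(b) applies.

\emph{Step 3: Fourier transform.} Fix a group and let $G=U(-\tilde h)R(X_{\tilde h})$. Let $\bar G$ be obtained by averaging $G$ over a partition of $I$ into intervals of length between $\eps$ and $2\eps$. Then $\|\bar G\|\le A_1$. Put
\[\widehat G(y)=\int_Ie^{iby(\omega-\omega_I)}\,\bar G(\omega)\,d\omega .\]
We have $\int U(-d_i)(G-\bar G)=\int gG$, where $g$ is $U(-d_i)$ minus its averages. Here $\|g\|_1+\eps\Var g\le C|b|\eps^2\ell\le C\ell^{4/3}$. By Lemma \ref{lem:bv} and \eqref{parallel}, the contribution of the arc $i$ to $\tG(R)$ therefore has norm at most
\begin{equation}\label{contr}
Ce^{C\zeta N}w_i\,\big(\|\widehat G(y_i)\|+\ell^{13/12}A_1\big).
\end{equation}
Always $\|\widehat G\|\le2\ell A_1$. Call the arc \emph{resonant} if $\|\widehat G(y_i)\|>\ell^{25/24}A_1$.

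\emph{Step 4: resonant arcs are rare.} By Plancherel's theorem $\int\|\widehat G(y)\|^2dy\le C\ell A_1^2/|b|$. So the set
\[Y=\{y:\ \|\widehat G(y)\|>\tfrac12\ell^{25/24}A_1\}\]
has measure at most $C\eps\ell^{1/12}$. Moving $y$ by $O(\ell^{7/4})$ changes $\widehat G$ by $O(\ell^{13/12}A_1)$. By \eqref{parallel}, the vertical $\ell^{7/4}$-neighbourhood of a resonant arc thus lies in
\[\{(\omega,\tilde h'(\omega)+y):\ \omega\in I,\ y\in Y\}.\]
Summed over all groups, these sets have area at most $C\ell^{1/12}$.

Hence there is $H:\Sigma\to[0,1]$ that equals $1$ on all resonant arcs, is $\ell^{-7/4}$-Lipschitz in $\xi$, and has $\int H\,d\nu\le C\ell^{1/12}$. Corollary \ref{cor:nc} at the scale $\ell^{1/60}$ bounds the mass of the resonant arcs by
\[C\lambda\,\big(\ell^{1/24}+\ell^{\delta/60}+2^{-N/2}\ell^{-7/4}\big)\le C\lambda\,\ell^{\delta/60}.\]

\emph{Step 5: conclusion.} Summing \eqref{contr} gives $\|\tG(R)\|\le Ce^{C\zeta N}\lambda\,\ell^{\delta/60}A_1$, and $\ell^{\delta/60}A_1\le\ell^{\delta/120}\sA$. Combine this with \eqref{step1}, Proposition \ref{prop:compare}(b) and \eqref{N}:
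\[\lambda^{p-1}\|\langle V,R\rangle\|\le C\ell^{\delta/300}\sA+C\ell^{-p}\sB .\]
Take the supremum over $V$. For large $b_0$ the first term is at most $\sA/2$, and $\sA$ is finite.
\end{proof}

\subsection{Test functions and weak mixing}

For an operator-valued function $\Psi$ on $\Sigma$, extended by zero, put
\[|\Psi|_*=\|\Psi\|_1+\sup_{0\ne z\in\IR^2}|z|^{-2p}\,\|\Psi(\cdot+z)-\Psi\|_1 .\]
Then, for $0<s\le1$,
\begin{equation}\label{test}
\left\|\int_\Sigma\Psi R\,d\nu\right\|\le C(1+|b|)\,\big(s^{-p}\|\Psi\|_1+s^p|\Psi|_*\big)\,\sA .
\end{equation}
To see this, let $\Psi_k$ be a mollification of $\Psi$ at the scale $s_k=2^{-k}s$. The quantity $\|\cdot\|_1+s_k\|\nabla\cdot\|_1$ is at most $C\|\Psi\|_1$ for $\Psi_0$, and at most $Cs_k^{2p}|\Psi|_*$ for $\Psi_{k+1}-\Psi_k$. Apply Lemma \ref{lem:bv} to these functions, multiplied by $U(h)$, along the lines of slope $c_0$, and sum.

For a Lipschitz function $G$ on $M$ let $\Psi_G=\int_0^\sigma(G\circ\Phi^t)\,U(-t)\,dt$. We have $R\circ\Phi^t=U(-t)R+O(\sup\|F\|)$ for bounded $t$. Hence
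\begin{equation}\label{volume}
\int_MGR\,d\mu=\Big(\int\sigma\,d\nu\Big)^{-1}\int_\Sigma\Psi_GR\,d\nu+O(\sup|G|\,\sup\|F\|).
\end{equation}
Theorem \ref{thm:growth}(b) and Fubini's theorem give $\nu(B_\eta)\le C\eta^\beta$. Off $B_\eta$, the function $\Psi_G$ obeys the same kind of Lipschitz bound as $f$. Choosing $\eta=|z|^{1/3}$, we find $|\Psi_G|_*\le C(1+|b|)\|G\|_{\Lip}$. Therefore
\begin{equation}\label{GR}
\left\|\int_MGR\,d\mu\right\|\le C(1+|b|)^2\,\|G\|_{\Lip}\,(\sA+\sB).
\end{equation}

\begin{corollary}\label{cor:wm}
Every eigenfunction of the flow is constant.
\end{corollary}

\begin{proof}
Let $|b|\ge b_0$, $\cH=\mathbb C$ and $Z=\zeta\downarrow0$. By the spectral theorem, $\zeta R$ converges in $L^2(\mu)$ to the projection of $F$ on the eigenspace of frequency $b$. By Proposition \ref{prop:high} and \eqref{GR} this projection vanishes for every Lipschitz $F$. So there is no eigenfrequency with $|b|\ge b_0$. By ergodicity the eigenfrequencies form a group. Hence $0$ is the only one, and its eigenfunctions are constant.
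\end{proof}

\subsection{Bounded frequencies}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
It remains to treat $|b|\le b_0$. Fix a small scale $\ell$ with $1+b_0\le\ell^{-8/3}$. Apply Propositions \ref{prop:grow} and \ref{prop:compare}(b), with the translates as shadows, and average over $z$. Using \eqref{N} we get
\begin{equation}\label{LY}
\sA\le C\ell^{\delta/2-p}\sA+C(\ell)\,\sB+C(\ell)\sup_\Psi\left\|\int\Psi R\,d\nu\right\| .
\end{equation}
Here $\Psi$ runs over the functions $U(-h(\omega))\,\mathbf 1\{\omega\in I,\ |\xi-h'(\omega)|\le\eps\}$, with $(h,I)$ normalized. Their norms $|\Psi|_*$ are bounded. We fix $\ell$ so that the first term is at most $\sA/2$.

Suppose that the theorem fails for every $\zeta_0$ and $C$. Then there is a sequence of data with
\[\sA_j=1,\qquad\sB_j\to0,\qquad\zeta_j\to0,\qquad b_j\to b .\]
For the uniform statement we also let the table vary, with $\cR_Q$ fixed. After passing to a subsequence, the tables converge to a table with the same bounds, and they all have the same transparent discs. Objects without an index refer to the limit table.

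By \eqref{LY} there are unit vectors $e_j$ and functions $\Psi_j$ as above with $|\langle\int\Psi_jR_j\,d\nu,e_j\rangle|\ge c$. Sets of scalar functions bounded in $|\cdot|_*$ are precompact in $L^1$. So \eqref{test} gives a subsequence and a linear functional $u$ with the following property:
\begin{equation}\label{limit}
\sup_j|\Psi'_j|_*<\infty\ \text{ and }\ \|\Psi'_j-\psi\,\mathrm{Id}\|_1\to0\quad\Longrightarrow\quad\Big\langle\int\Psi'_jR_j\,d\nu,\,e_j\Big\rangle\to u(\psi).
\end{equation}
We have $U_j(t)-e^{-ibt}\to0$ uniformly for bounded $t$. Thus \eqref{limit} applies to a subsequence of the $\Psi_j$, and $u\ne0$.

Next we show that $u$ is a bounded function. For normalized fronts of any fixed length $\lambda$, the time $N$ is fixed while $\zeta_j\to0$. Proposition \ref{prop:grow} therefore gives
\[\limsup_j\ \sup_V\|\langle V,R_j\rangle\|\le C(\ell)\,\lambda,\]
with a constant independent of $\lambda$. Given a smooth $\psi$, approximate $\psi e^{-ibh}$ by step functions of mesh $\lambda$ along the lines of slope $c_0$. By Lemma \ref{lem:bv} the error is $O(\lambda^{1-p})$. Letting $\lambda\to0$, we obtain $|u(\psi)|\le C\|\psi\|_1$. So $u$ is integration against a bounded function, also denoted $u$. By \eqref{test} this representation extends to all $\psi$ with $|\psi|_*<\infty$.

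Write \eqref{renewal} for the first return map. Test it against a smooth function compactly supported in the nonsingular set of $T_0$. Near that support the maps $T_{0,j}$ and the times $\sigma_{0,j}$ converge, with bounded derivatives. Changing variables and using \eqref{limit}, we get
\[u=e^{-ib\sigma_0}\,u\circ T_0\quad\text{almost everywhere.}\]
So $u$ extends to an eigenfunction of the flow with frequency $b$. By Corollary \ref{cor:wm}, $b=0$ and $u$ is a nonzero constant.

On the other hand $\int R_j\,d\mu_j=0$. Formula \eqref{volume} with $G=1$, together with \eqref{limit}, gives $\int\sigma u\,d\nu=0$. This is a contradiction.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof $C$ may depend on $\Gamma$, but the exponents do not. We may assume $t\ge1$. The letter $\eps$ now denotes a free parameter in $(0,1)$.

\emph{Step 1: the Laplace transform.} Let $W'$ be a subarc of $W$. Apply Lemma \ref{lem:entrance} to it with $N=1/\eps$, and let $m$ be arc length on the retained part. Let $\theta$ be the travel time from a point of $W'$ to its image on a normalized front $h$. Invariance of the contact form gives $d(\theta+h)=-\langle dq,v\rangle|_{W'}$. So $\theta+h$ has Lipschitz constant at most $C$ on the front. On $W'$ we have
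\[R=U(\theta+h)\,U(-h)R(X_h)+O(\sup\|F\|).\]
For Lipschitz $F$ of mean zero, Lemma \ref{lem:bv} with $s=1$ and Theorem \ref{thm:apriori} give
\begin{equation}\label{Rm}
\left\|\int R\,dm\right\|\le C\eps^{-3}(1+|b|)^4\,\|F\|_{\Lip}.
\end{equation}

Now let $F$ be scalar. Put $K(t)=\int F\circ\Phi^t\,dm$ and $\widehat K(s)=\int_0^\infty e^{-st}K(t)\,dt$. Let $a_0=\zeta_0/3$. Take $\cH=\mathbb C^{n+1}$ and $Z=a_0+2a_0S$, where $Se_k=e_{k+1}$ for $0\le k<n$ and $Se_n=0$. For the observable $Fe_0$, the last coordinate of $\int R\,dm$ is
\[(2a_0)^n\,\widehat K^{(n)}(a_0+ib)/n!\,.\]
The bound \eqref{Rm} does not depend on $n$. So $\widehat K$ extends analytically to $\operatorname{Re}s>-a_0$, and obeys the bound \eqref{Rm} on $-a_0/2\le\operatorname{Re}s\le a_0$, with $b=\operatorname{Im}s$.

\emph{Step 2: inversion.} Suppose also that $F$ is constant on $\partial Q\times S^1$. Then $K$ has Lipschitz constant at most $C\|F\|_{\Lip}$. Convolve $K$ with a smooth probability density rescaled to $[0,\eps]$. The Laplace transform of this density is $O((1+\eps|b|)^{-6})$ in the strip. Moving the inversion contour to $\operatorname{Re}s=-a_0/2$, we get
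\begin{equation}\label{K}
|K(t)|\le C\,\big(\eps+\eps^{-8}e^{-a_0t/2}\big)\,\|F\|_{\Lip}.
\end{equation}

\emph{Step 3: generalized H\"older observables.} Let $\var_\alpha F=1$ and $\int F\,d\mu=0$. Put
\[F^+(X)=\max\Big\{\sup_{Y\in M}\big(F(Y)-\eps^{-1/2}\dist(X,Y)\big),\ \ \sup F-\eps^{-1/2}\dist(X,\partial Q\times S^1)\Big\},\]
and $F^-=-(-F)^+$. Then $F^-\le F\le F^+$. Both functions are constant on $\partial Q\times S^1$ and have Lipschitz norm at most $C\eps^{-1/2}$. Outside the $\eps^{1/2}$-neighbourhood of the boundary they differ from $F$ by at most $\osc_{\sqrt\eps}F$. Hence $|\int F^\pm d\mu|\le C\eps^{\alpha/2}$.

The measure $m$ is positive, so \eqref{K} for $F^\pm-\int F^\pm d\mu$ gives bounds from both sides. Adding the removed part of $W'$, we find
\[\left|\int_{W'}F\circ\Phi^t\,dm_W\right|\le C\,\big(\eps^{\alpha/2}+\eps^\gamma+\eps^{-9}e^{-a_0t/2}\big).\]
With $\eps=e^{-a_0t/20}$ this is at most $Ce^{-a_1t}$, where $a_1=\alpha\gamma a_0/40$.

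\emph{Step 4: the density.} The first $n$ collisions cut $W$ into at most $CC_2^n$ arcs of continuity, with $C_2\ge2$ independent of $\Gamma$. On each arc, $\phi$ is within $\|\phi\|_\Theta\Theta^n$ of a constant. Therefore
\[\left|\int_W(F\circ\Phi^t)\,\phi\,dm_W\right|\le C\|\phi\|_\Theta\,\big(C_2^ne^{-a_1t}+\Theta^n\big).\]
The choice $n=\lfloor a_1t/(2\log C_2)\rfloor$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
For Lipschitz $G$ and $dm=G\,d\mu$, Theorem \ref{thm:apriori} and \eqref{GR} give \eqref{Rm} with $\|G\|_{\Lip}$ in place of $\eps^{-3}$. So \eqref{K} holds with an extra factor $\|G\|_{\Lip}$. In general, replace $F$ and $G$ by the approximations of Step 3, with Lipschitz constants $\eps^{-1/4}$ instead of $\eps^{-1/2}$. For normalized $F$ and $G$ the $L^1(\mu)$ errors are $O(\eps^{\alpha/4})$. Choose $\eps$ as before.
\end{proof}

\section{Possible extensions, open problems}\label{sec:open}

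\subsection{Uniformity in the presence of corners}

For tables with corner points we have not shown that the constants depend only on geometric bounds. The obstacle is Lemma \ref{lem:count}. Its proof uses that a limiting orbit passes exactly through the corners at which a short beam splits. When the table varies, these corners can be slightly displaced, and the count breaks down.

\subsection{Explicit rates and other tables}

The treatment of bounded frequencies is by compactness, so it gives no numerical value for $a$. The finite horizon assumption cannot simply be dropped, since correlations for the infinite horizon Lorentz flow decay only polynomially \cite{BBM}. We make no claim in higher dimensions: both Lemma \ref{lem:count} and Step 2 of Proposition \ref{prop:high} use that the section is a surface.

\appendix
\section{Appendix}

\subsection{Corner series}\label{app:cusp}

Sharp asymptotics for a series in a cusp were found by Chernov and Markarian \cite{ChM07}. The cruder Lemma \ref{lem:series} has a short proof.

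\begin{proof}[Proof of Lemma \ref{lem:series}]
Put the corner at the origin, with its bisector along the positive $x$-axis. At the $j$-th collision, let $x_j$ be the abscissa and $\theta_j$ the angle between the wall and the axis. Let $\psi_j\ge\theta_j$ be the angle between the outgoing velocity and the negative $x$-axis, and let $\tau_j$ be the next flight. Within the series,
\[\psi_j=\psi_{j-1}+2\theta_j,\qquad\cos\varphi_j=\sin(\psi_j-\theta_j),\qquad x_j-x_{j+1}=\tau_j\cos\psi_j .\]
Hence $\sum\theta_j\le C$. At a corner of positive angle this bounds the number of collisions, and both claims follow.

At a cusp $\theta_j\asymp x_j$, so $\sum x_j\le C$. The tangent to a wall at abscissa $x$ meets the axis near $x/2$. Together with time reversal this gives $\frac13\le x_{j+1}/x_j\le3$, and so
\begin{equation}\label{height}
\tau_j\sin\psi_j\asymp x_j^2 .
\end{equation}
The abscissae decrease while $\psi_j<\pi/2$, and increase afterwards. While they decrease, $1/x_{j+1}-1/x_j\le C/\sin\psi_1$. Since $\sum x_j\le C$, the series is finite. Also $\sum\tau_j\le\sum|x_j-x_{j+1}|+C\sum x_j^2\le C$. This proves (a).

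For (b), let $d=x_k$ be the least abscissa. Then $n\le C/d$, so we may assume that $d$ is small in terms of $d_0$. Multiplicative constants may now depend on $d_0$, but the exponents will not.

\emph{The series starts far from its deepest point.} We have $\psi_1\le Cx_1$. This is trivial unless $x_1$ is small, and in that case the incoming flight crosses the abscissa $2x_1$, where the cusp has width $O(x_1^2)$. As long as $\psi_j\le\pi/4$, \eqref{height} gives
\[\psi_{j+1}-\psi_j\le Cx_j\le C\psi_j\,(x_j-x_{j+1})/x_j .\]
Hence $\pi/4\le\psi_1(x_1/d)^{C}$, and it follows that $x_1/d\ge c\,d^{-\gamma_1}$ for some $\gamma_1>0$.

\emph{The beam widens on the way in.} Let $\Xi_j$ be the width at the $j$-th collision, per unit of initial angle, and let $J_j$ be the expansion just after it. By \eqref{mirror},
\[\Xi_{j+1}=\Xi_j+\tau_jJ_j,\qquad J_j=J_{j-1}+2\cK_j\Xi_j/\cos\varphi_j .\]
For $j<k$, \eqref{height} gives $1/\cos\varphi_j\ge1/\sin\psi_j\ge c\,(1/x_{j+1}-1/x_j)$. Summing, we get $J_j\ge c\,\Xi_i/x_i$ whenever $i\le j<k$ and $x_{j+1}\le x_i/2$. So the width is at least $(1+c)\Xi_i$ by the time the abscissa has dropped to $x_i/4$. The width is bounded below once the abscissa is less than $d_0/4$. Iterating, we obtain
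\[\Xi_k\ge c\,(x_1/d)^{\gamma_2}\ge c\,d^{-\gamma}\]
for some positive $\gamma_2$ and $\gamma$.

\emph{Many collisions follow.} We have $\psi_k=\pi/2+O(d)$. While the abscissa is below $2d$ and $\psi\le3\pi/4$, each collision changes $\psi$ by $O(d)$ and the abscissa by $O(d^2)$. So at least $c/d$ further collisions occur, and each adds at least $c\,\Xi_k$ to the expansion. Thus $J\ge c\,d^{-1-\gamma}\ge c\,n^{1+\gamma}$.
\end{proof}

\subsection{The growth theorem}\label{app:growth}

We estimate the variation of $1/J$, as Rychlik \cite{Ry} does for interval maps. This makes homogeneity strips unnecessary. A \emph{cell} is a maximal interval of rays of a beam that stay nonsingular for the time considered. Variations are summed over cells.

\begin{lemma}\label{lem:return}
Consider a beam of bounded length and bounded $\chi$. Suppose it issues from $\Sigma$, or from wall points at distance at least $d_0$ from the cusps. Follow it until its next visit to $\Sigma$, and let $n$ be the number of collisions on the way. The following hold, with constants depending on these bounds.
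\begin{enumerate}
\item[(a)] For each $j$, the rays with $n\ge j$ are covered by at most $C$ intervals on which $\varphi_j$ is monotone. At most $C$ rays become singular on the flight after the $j$-th collision.
\item[(b)] The set $\{n>N\}$ has measure at most $CN^{-\gamma}$.
\item[(c)] If the beam issues from $\Sigma$, then $\Var\min(1/J,s)\le v(s)$, where $v(1)\le C$ and $v(s)\to0$ as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each flight makes at most $C$ cuts. This suffices except at a cusp. There, the rays leaving one wall along a short link form a region bounded by a single decreasing curve. So the rays of a beam that continue the series form one subinterval, and the number of intervals does not grow.

(b) By (a) there are at most $CN$ cells with $n\le N$. Their images have bounded length. Use Lemma \ref{lem:series}(b) and sum over dyadic ranges of $n$.

(c) A flight from $\Sigma$ to a wall has length at least $c_0$. The width at each collision is thus at least $c_0$, and $J\ge c/\cos\varphi_j$. So for $j\le n$,
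\[1/J\le C\min\{j^{-1-\gamma},\cos\varphi_j\}.\]
By Lemma \ref{lem:chi}, $|d(1/J)|\le CJ^{-1}\sum_j|d\varphi_j|/\cos\varphi_j$. Put $s_j=\min\{s,(1+j)^{-1-\gamma}\}$. By (a), the jumps and the continuous part together give
\[\Var\min(1/J,s)\le C\sum_{j\ge0}\Big(s_j+\int_0^{\pi/2}\min\Big\{1,\frac{s_j}{\cos\varphi}\Big\}\,d\varphi\Big)\le C\sum_{j\ge0}s_j\log\frac e{s_j}.\]
The last sum is finite and tends to zero with $s$.
\end{proof}

Fix $n_0$ and $s>0$. Call a ray \emph{tame} if $J<1/s$ on each of its first $n_0$ returns. Tame rays have boundedly many collisions, all with $\cos\varphi\ge cs$, and by Section \ref{app:cusp} they stay away from the cusps. The next lemma is a version of the linear complexity bound of De Simoi and T\'oth \cite{DT}.

\begin{lemma}\label{lem:count}
There is $l=l(n_0,s)>0$ such that, on a front with $|I|\le l$, at most $Cn_0^2$ cells of $T_0^{n_0}$ contain a tame ray. The constant $C$ does not depend on $s$ or $n_0$.
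\end{lemma}

\begin{proof}
It suffices to prove the bound along a subsequence of any sequence of fronts shrinking to a point. We may assume that the same itineraries of tame rays occur on all these fronts. Each itinerary has a limiting trajectory, of duration at most $Cn_0$. Its collisions are transversal, but they may lie at corner points, and its links may have length zero. If the walls are prolonged past the corners, the itinerary defines a smooth dispersing dynamics for all nearby rays.

The limiting trajectories form a tree. It cannot branch at an interior point of a wall, since a transversal wall stops all nearby rays. So it branches only on arrival at a corner point $z$. All tame rays passing on the same side of $z$ continue in the same way. Indeed, they meet the same first wall near $z$, if any. After a reflection there, they all hit the other wall if the limiting direction points out of $Q$, and none of them does otherwise. Thus each branching is into a left and a right part.

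Along a beam, lateral position and direction increase together. So either all rays of the left part point to the left of the limiting direction, or all rays of the right part point to its right. Consider the part for which this holds. Each of its rays is obtained from the limiting ray by a rotation about $z$ followed by a translation to the same side. Such a family of rays stays dispersing under all later reflections. The rays of this part therefore remain on a common side of their limiting trajectory, and it never branches again.

Consequently all branchings lie on one trajectory. Its successive arrivals at corners are at least $c$ apart in time, so the tree has at most $Cn_0$ leaves. The trajectory of a leaf meets closed transparent discs at most $Cn_0$ times. Each time, the rays that enter the disc form an interval. This gives at most $Cn_0^2$ sequences of walls and discs in all. Two tame rays with the same sequence lie in the same cell, because no obstacle or disc fits between them.

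Without corner points there is no branching. In that case the argument also applies when the table varies along a convergent sequence, so $l$ depends on $Q$ only through $\cR_Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(a)]
The function $1/J$ for $T$ is a product of $n_0$ factors, one for each return. Split each factor as $\min(1/J,s)+(1/J-s)_+$ and expand. With our convention $\Var(gg')\le\Var g\,\Var g'$ on each interval. By Lemma \ref{lem:return}(c), the terms containing a factor of the first kind have total variation at most $C^{n_0}v(s)$.

The remaining term vanishes off the tame rays and is at most $Ce^{-cn_0}$. On each cell it is Lipschitz with a constant $C(n_0,s)$. On a front with $|I|\le l\le l(n_0,s)$ we thus have
\[\Var(1/J)\le Cn_0^2e^{-cn_0}+C^{n_0}v(s)+C(n_0,s)\,l .\]
Choose $n_0$, then $s$, then $l$, so that this is at most $1/4$.

The image density has the same variation as $g/J$. If $|I|\le l$ we are done. Otherwise cut $I$ into intervals $I_i$ with lengths in $[l/2,l]$, and let $v_i$ be the variation of $g$ inside $I_i$. Then
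\[\Var(g/J)\le\sum_i\big(\tfrac14\sup_{I_i}g+\tfrac18v_i\big),\qquad\sup_{I_i}g\le v_i+\frac2l\int_{I_i}g .\]
This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(b)]
By (a), the density of $T^k_*m_V$ has variation at most $C(|I|+2^{-k})$. The variation bounds the sum of its suprema over the image fronts. So it suffices to show that $m_V(B_\eta)\le C\eta^\beta$ for every front.

Let $N$ be large. By Lemma \ref{lem:return}, the rays with more than $N$ collisions in one of the $n_0$ returns have measure at most $CN^{-\gamma}$. The other rays fill at most $CN^{n_0}$ cells. Remove from these the rays with $J>N^{n_0+1}$ and the rays within $N^{-n_0-1}$ of the end of a cell. This costs measure at most $C/N$. We claim that every remaining point $x$ lies outside $B_\eta$ for $\eta=N^{-C}$, which proves (b).

Along the orbit of $x$ we have $\cos\varphi_j\ge c/J$. In the coordinates (width, angle), the derivative up to any collision is, up to sign, a nonnegative matrix of determinant one. It sends $(h'',1)$ to a vector of length at most $CJ$. So it and its inverse have norm at most $CJ$. The derivative between any two collisions is therefore at most $N^C$.

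A single collision has $C^{1,1}$ norm at most $C\cos^{-3}\varphi$, where $\varphi$ is its angle. By the chain rule, the second derivatives of the compositions are at most $N^C$ wherever the preceding bounds hold up to a factor two. By continuity, all these bounds persist on a ball of radius $N^{-C}$ about $x$, for the dynamics with the itinerary of $x$.

It remains to see that this is the true itinerary. Widths do not decrease, and $h''\ge c_0$. So the cell of $x$ sweeps a tube of half-width at least $N^{-C}$ around each of its flights. The tube contains no other obstacle, and its rays cross the same discs. Orbits from a smaller ball, still of radius $N^{-C}$, stay in these tubes. This proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:entrance}]
Constants here depend on $\Gamma$. On $W$ we have $0\le\varrho\le1/\kappa_{\min}+\tau_{\max}$. With the angle and curvature conditions, this shows that $\omega$ is a parameter on $W$, that $dm_W/d\omega$ is bounded and Lipschitz, and that $|\chi|\le C$.

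Apply Lemma \ref{lem:return} to this beam, started from $W_0$. Remove the rays with $n>N$, and those with $\cos\varphi_j<N^{-2}$ for some $j$. Since $|d\omega|\le2|d\varphi_j|$, they have measure at most $CN^{-\gamma}$. The rest consists of at most $CN$ intervals, and on it $\Var(1/J)\le CN^3$ by Lemma \ref{lem:chi}.

Now apply $T$ a further $k=k(\Gamma)$ times. By Lemma \ref{lem:chi} the images then satisfy $|\chi|\le D$, so they are fronts. By Lemma \ref{lem:return}(c), the variation grows by a bounded factor.
\end{proof}

\subsection{Ergodicity}\label{app:erg}

The following is a form of Hopf's argument, with fronts in place of invariant manifolds. For the facts on sets of finite perimeter see \cite[Chapter 5]{EG}.

\begin{proof}[Proof of Theorem \ref{thm:erg}]
Let $E\subset\Sigma$ be the trace of an invariant set.

\emph{Step 1: two families of arcs that rarely cross.} Given $\eps>0$, take a smooth $\psi:\Sigma\to[0,1]$ with $\|\psi-\mathbf 1_E\|_1\le\eps$. Disintegrate $\psi\,d\nu$ along the lines of slope $c_0$ and apply $T^k$. By Theorem \ref{thm:growth}(a), for large $k$ the image densities have integrated variation at most $C$, independently of $\psi$. Decomposing them into level sets, we can write
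\[(\psi\circ T^{-k})\,d\nu=\int m_V\,dP^+(V),\]
where $P^+$ is a measure on fronts of total mass at most $C$.

The time reversal $(\omega,\xi)\mapsto(\omega+\pi,-\xi)$ conjugates $T$ to $T^{-1}$. So $((1-\psi)\circ T^k)\,d\nu$ has a similar representation by a measure $P^-$ on arcs with slopes in $[-C_1,-c_0]$. The arcs of each family lie in the leaves of a $C^1$ foliation of an open set. By a change of variables and the invariance of $E$,
\begin{equation}\label{cross}
(P^+\times P^-)\{\text{intersecting pairs}\}\le C\int(\psi\circ T^{-k})\,((1-\psi)\circ T^k)\,d\nu\le C\eps .
\end{equation}

\emph{Step 2: $E$ has finite perimeter.} Divide $\Sigma$ into rectangles with sides comparable to $l$, and take $\eps\ll l^2$. Let $E_l$ be the union of the rectangles of which $E$ fills at least half. Suppose $S\subset E_l$ is adjacent to a rectangle $S'$ outside $E_l$. The arcs meeting $S$ have $P^+$-measure at least $cl$, and those meeting $S'$ have $P^-$-measure at least $cl$.

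Two such arcs intersect unless one of them ends within $Cl$ of $S$. By \eqref{cross}, the arcs ending there have $(P^++P^-)$-measure at least $cl/2$. So there are at most $C/l$ such pairs of rectangles, and $E_l$ has perimeter at most $C$. Since $E_l\to E$ in measure, $E$ has finite perimeter.

\emph{Step 3: the perimeter in $\Sigma$ is zero.} Let $\partial^+$ be the part of the reduced boundary of $E$ in $\Sigma$ where the tangent has slope in $[0,\infty]$. The singular set of $T$ is covered by countably many $C^1$ curves of negative slope, so it meets $\partial^+$ in a set of zero length. Elsewhere $T$ is an injective local diffeomorphism preserving $E$.

Thus $T$ maps $\partial^+$ into itself, up to zero length, and multiplies $\int|d\omega|$ by at least $3$. This integral is finite, so it vanishes. On $T\partial^+$ the slopes are finite, so $T\partial^+$ has zero length, and then so has $\partial^+$. By time reversal the rest of the reduced boundary has zero length too. Hence $\mathbf 1_E$ is almost everywhere constant on each cylinder.

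It follows that the indicator of the invariant set is almost everywhere constant over each transparent disc. By refining and translating the array, we can put any interior point of $Q$ inside such a disc. Since the interior of $Q$ is connected, the invariant set is trivial.
\end{proof}

\end{document}
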